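\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\ocal}{\mathcal O}
\newcommand{\pcal}{\mathcal P}
\newcommand{\wcal}{\mathcal W}
\newcommand{\ecal}{\mathcal E}
\newcommand{\tcal}{\mathcal T}
\newcommand{\bcal}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pic}{\operatorname{Pic}^0}

\title[ZARISKI DENSE BRODY CURVES]{ZARISKI DENSE BRODY CURVES ON CALABI--YAU HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
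\maketitle

\begin{abstract}
We prove that almost every hypersurface of degree $n+2$ in $\PP^{n+1}$, $n\geq 3$, and in particular almost every quintic threefold, contains a Zariski dense Brody curve, that is, an entire curve with bounded derivative which lies in no proper subvariety. The curve is quasi-periodic and fills a real torus of dimension $n$ close to a plane cubic. It is given by a series of theta functions, whose convergence is a problem of small divisors. Its Zariski density is deduced from a first order obstruction at a singular point of one special hypersurface. We also show that a projective variety containing an elliptic curve with Diophantine normal bundle contains either a Zariski dense Brody curve or a divisor of negative Kodaira dimension through the elliptic curve.
\end{abstract}

\tableofcontents

\section{Introduction}

A nonconstant holomorphic map from $\C$ to a compact complex space is a \emph{Brody curve} if its derivative is bounded with respect to a hermitian metric. By Brody's theorem \cite{Br}, these curves are the only obstruction to Kobayashi hyperbolicity. The proof rescales a sequence of discs around points which one is not free to choose, so it does not tell where the limit curve lies. This is felt as soon as the theorem is used in a finer setting. In the version for compact Deligne--Mumford analytic stacks of Borghesi and Tomassini \cite{BT}, for instance, the curve is first found in the coarse moduli space, and a separate argument is needed because it may fall into the branch locus. Duval \cite{Du} showed that some control can be recovered for entire curves. For Brody curves the loss is real: by blowing up a curve in an abelian threefold, Winkelmann \cite{Wi} obtained a manifold which has dense entire curves, but all of whose Brody curves lie in the exceptional divisor.

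One is led to ask which projective manifolds contain a \emph{Zariski dense} Brody curve. Projective spaces and abelian varieties do. Manifolds of general type should not, by the conjecture of Green--Griffiths and Lang \cite{GG,La}. Calabi--Yau manifolds are the borderline case, and there Campana's conjecture \cite{Ca,CW} predicts dense entire curves. It is now known that they are never hyperbolic \cite{OA1,QT}, that K3 surfaces are Oka manifolds \cite{OA2}, and that so are certain fibred Calabi--Yau manifolds of higher dimension \cite{XZ,ADGWX}. As Winkelmann's example shows, an abundance of entire curves does not answer our question. In dimension two, Zariski dense Brody curves occur as leaves of the Levi-flat hypersurfaces in the K3 surfaces glued by Koike and Uehara \cite{Ko,KU}. To our knowledge none had been found on a Calabi--Yau manifold of Picard number one and dimension at least three.

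The main result of this paper answers the question for almost all members of the most classical family: \emph{for every $n\geq3$, the hypersurfaces of degree $n+2$ in $\PP^{n+1}$ which contain no Zariski dense Brody curve form a set of real Hausdorff codimension at least two, hence of measure zero} (Theorem \ref{main}). The curves that we construct have derivative bounded from below as well, and each of them is dense in a real analytic torus of dimension $n$.

In Sections \ref{formal} and \ref{conv} we work with an arbitrary projective variety $X\subset\PP^N$ of dimension $n$, containing an elliptic curve $E$ whose normal bundle is a sum $L_1\oplus\dots\oplus L_{n-1}$ of line bundles of degree zero. The total space of such a sum is foliated by copies of $\C$, and we would like to transport them to $X$. For curves in surfaces this is Arnol'd's linearization theorem \cite{Ar}; see \cite{IP,GS} for higher codimension. A Calabi--Yau manifold always has the resonance $L_1\otimes\dots\otimes L_{n-1}=\ocal$, which the hypotheses of the linearization theorems exclude. We therefore drop one summand, as P\"oschel \cite{Po} does for invariant manifolds of maps near a fixed point, and solve the equations of $X$ by a series
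$$
\Theta(z,y)=\sum_\alpha\theta_\alpha(z)\,y^\alpha
$$
in the remaining $n-2$ normal variables, with theta functions as coefficients. Each $\theta_\alpha$ is found by inverting a matrix of fixed size. Under a Diophantine condition, the method of Siegel \cite{Si} and Brjuno \cite{Bj} shows that the series converges (Theorem \ref{convergence}). For fixed $y$, the map $z\mapsto[\Theta(z,y)]$ is then a Brody curve.

The image of $\Theta$ is a piece of analytic hypersurface in $X$, and the essential difficulty is to prove that it is not algebraic. If it were, $X$ would contain a divisor of negative Kodaira dimension. On the general quintic threefold the absence of such divisors would follow from Clemens' conjecture on rational curves, which we do not assume. Instead, in Section \ref{cubics} we study the plane cubics on Calabi--Yau hypersurfaces, and we find a singular hypersurface for which the series stops at the linear terms and parametrizes a scroll through a singular point. In Section \ref{transc} we perturb its equation. If the image of $\Theta$ stayed algebraic, the first variation of $\Theta$ in the normal directions would extend to the singular point, where it cannot exist. The use of a first variation to exclude integrability goes back to Poincar\'e and Melnikov; the extension is provided by Lemma \ref{extension}. A specialization argument completes the proof in Section \ref{proof}.

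Finally, in Section \ref{subv} we describe the Ahlfors currents of our curves, prove the alternative stated at the end of the abstract, and point out what is left open.

\section{Preliminaries}

\subsection{Notation and definitions}
\begin{itemize}
\item $\pcal_k$ is the space of forms of degree $k$ on $\C^{N+1}$, and $X_F\subset\PP^N$ is the hypersurface defined by $F\in\pcal_k$. Derivatives of maps to $\PP^N$ are measured with the Fubini--Study metric.
\item A subset of a manifold of real dimension $m$ is \emph{thin} if its Hausdorff dimension is at most $m-2$. Nowhere dense complex analytic subsets are thin. Thinness is preserved by countable unions, and by holomorphic maps between manifolds of the same dimension.
\item $E=\C/\Lambda$ is an elliptic curve and $\Pic(E)$ its group of line bundles of degree zero. We fix on $\Pic(E)$ a flat invariant distance $\rho$ of diameter at most $1$. Each $M\in\Pic(E)$ is the flat bundle of a unique unitary character $\chi_M:\Lambda\to U(1)$. If $M$ is nontrivial, then $H^0(E,M)=H^1(E,M)=0$.
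\item Throughout, $n\geq3$. The standard basis of $\Z^{n-1}$ is $e_1,\dots,e_{n-1}$, and $\one=e_1+\dots+e_{n-1}$. For $\beta\in\Z^{n-1}$ and $L_1,\dots,L_{n-1}\in\Pic(E)$ we write $|\beta|=\sum|\beta_j|$ and $L^\beta=\bigotimes L_j^{\beta_j}$, and we put
$$\Sigma=\{\ocal,L_1,\dots,L_{n-1}\}.$$
\item $I$ always denotes a subset of $\{1,\dots,n-1\}$ with $n-2$ elements. We regard $\N^I\subset\Z^I$ as subsets of $\Z^{n-1}$.
\end{itemize}

\subsection{Theta functions}
An embedding $E\subset\PP^N$ lifts to an entire map $\theta_0:\C\to\C^{N+1}\smallsetminus\{0\}$, which satisfies $\theta_0(z+\lambda)=j_\lambda(z)\theta_0(z)$ for $\lambda\in\Lambda$ and suitable zero-free functions $j_\lambda$. For $k\geq 1$ and $M\in\Pic(E)$, the space
$$\Gamma_k(M)=H^0(E,\ocal_E(k)\otimes M^{-1})$$
consists of the entire functions with $s(z+\lambda)=\chi_M(\lambda)^{-1}j_\lambda(z)^ks(z)$. We give it the norm
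$$\|s\|=\sup_{z\in\C}\frac{|s(z)|}{|\theta_0(z)|^k},$$
and use the same formula for vector valued $s$. Multiplication maps $\Gamma_k(M)\times\Gamma_{k'}(M')$ to $\Gamma_{k+k'}(M\otimes M')$, with $\|ss'\|\leq\|s\|\,\|s'\|$. By Riemann--Roch, the dimension of $\Gamma_k(M)$ does not depend on $M$. These spaces are therefore locally the fibres of a holomorphic vector bundle over $\Pic(E)$, on which the norm is continuous.

\subsection{Diophantine elliptic curves}

\begin{defin}
A tuple $(L_1,\dots,L_{n-1})$ in $\Pic(E)$ is \emph{nonresonant up to order $m\geq1$} if $L^\beta\neq\ocal$ for all $\beta\notin\Z\one$ with $|\beta|\leq m+1$. It is \emph{Diophantine} if there are $c,\sigma>0$ such that
$$\rho(L^\beta,\ocal)\geq c\,|\beta|^{-\sigma}\qquad\text{for all }\beta\notin\Z\one .$$
An elliptic curve in the smooth locus of an $n$-dimensional variety is \emph{Diophantine} if its normal bundle is the direct sum of a Diophantine tuple.
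\end{defin}

These conditions do not depend on the ordering, and involve only the structure of $\Pic(E)$ as a real torus. Nonresonance up to order $1$ implies that the $L_j$ are nontrivial and pairwise distinct.

\begin{lemma}\label{arith}
If the tuple is nonresonant up to order $m$, then $L^\alpha\notin\Sigma$ for $\alpha\in\N^I$ and $2\leq|\alpha|\leq m$. If it is Diophantine, then $L^\beta\neq\ocal$ for $0\neq\beta\in\Z^I$, and there is a function $\omega(m)=c_0m^{-\sigma}\leq1$ such that, for $\alpha\in\N^I$,
$$
\rho(L^\alpha,\ocal)\geq\omega(|\alpha|)\quad(|\alpha|\geq1),\qquad
\rho(L^\alpha,\Sigma)\geq\omega(|\alpha|)\quad(|\alpha|\geq2).
$$
\end{lemma}

\begin{proof}
Let $i$ be the index missing from $I$. A nonzero element of $\Z^I$ has $i$-th coordinate zero, so it is not in $\Z\one$. If $\alpha\in\N^I$ and $|\alpha|\geq2$, this applies to $\alpha-e_j$ for $j\in I$. The vector $\alpha-e_i$ has exactly one negative coordinate, so it is not in $\Z\one$ either. Since $|\alpha-e_j|\leq|\alpha|+1$ for every $j$, all the statements follow.
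\end{proof}

\begin{lemma}\label{liouville}
In the torus $\T$ of tuples with $L^\one=\ocal$, those which are not Diophantine form a thin set.
\end{lemma}

\begin{proof}
Let $k=\dim_\R\T$ and $\eta>0$. Choose $\sigma>0$ so large that $\sum_{\beta\ne0}|\beta|^{2-\sigma\eta}<\infty$. For $\beta\notin\Z\one$ put $\delta=|\beta|^{-\sigma}$ and $A_\beta=\{\rho(L^\beta,\ocal)<\delta\}\subset\T$. A tuple which is not Diophantine lies in infinitely many $A_\beta$.

The map $L\mapsto L^\beta$ is a surjective homomorphism $\T\to\Pic(E)$, so it preserves Haar measure, and its Lipschitz constant is $O(|\beta|)$. Hence the $\delta$-neighbourhood of $A_\beta$ has measure $O(|\beta|^2\delta^2)$, and $A_\beta$ is covered by $O(|\beta|^2\delta^{2-k})$ balls of radius $\delta$. The $(k-2+\eta)$-th powers of their radii add up to $O(|\beta|^{2-\sigma\eta})$. By the choice of $\sigma$, the exceptional set has $(k-2+\eta)$-dimensional Hausdorff measure zero.
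\end{proof}

\section{Formal tubes around an elliptic curve}\label{formal}

In this section and the next, $X\subset\PP^N$ is an irreducible projective variety of dimension $n$, defined as a scheme by a system $F=(F_1,\dots,F_s)$ of forms of the same degree $d\geq2$. We assume that $X$ is smooth along an elliptic curve $E\subset X$, and that
$$N_{E/X}=L_1\oplus\dots\oplus L_{n-1}$$
with $L_j\in\Pic(E)$ nontrivial and pairwise distinct.

The differential $dF(\theta_0)$ is a bundle map $\ocal_E(1)^{\oplus(N+1)}\to\ocal_E(d)^{\oplus s}$ of constant rank. Let $\tcal$ be its kernel. There are exact sequences
\begin{equation}\label{euler}
0\to\ocal\to\tcal\to T_X|_E\to0,\qquad 0\to T_E\to T_X|_E\to N_{E/X}\to0,
\end{equation}
and $T_E$ is trivial. For $M\in\Pic(E)$ consider the linear map
$$A_M:\Gamma_1(M)^{N+1}\to\Gamma_d(M)^s,\qquad A_M\xi=dF(\theta_0)\xi .$$

\begin{lemma}\label{operator}
Let $M\notin\Sigma$. Then $A_M$ is injective, and its image consists of all $b$ such that $b(z)$ lies in the image of $dF(\theta_0(z))$ for every $z$. Moreover there are constants $C,\kappa\geq1$, independent of $M$, such that
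$$\|\xi\|\leq C\,\rho(M,\Sigma)^{-\kappa}\,\|A_M\xi\|.$$
\end{lemma}

\begin{proof}
By \eqref{euler}, $\tcal\otimes M^{-1}$ is a successive extension of nontrivial line bundles of degree zero. So its $H^0$ and $H^1$ vanish, which gives the first assertion.

Near any $M_0\in\Pic(E)$, the map $A_M$ is a matrix depending holomorphically on $M$, and some maximal minor does not vanish identically. If $M_0\notin\Sigma$ we can choose a minor which does not vanish at $M_0$. By Cramer's rule, $A_M$ has a left inverse which is meromorphic near $M_0$, and holomorphic there if $M_0\notin\Sigma$. The estimate follows by compactness of $\Pic(E)$.
\end{proof}

By \eqref{euler}, the space $H^0(\tcal\otimes L_j^{-1})$ is isomorphic to $H^0(N_{E/X}\otimes L_j^{-1})$, which is a line. We choose a generator $\theta_{e_j}\in\Gamma_1(L_j)^{N+1}$. Its image in $N_{E/X}\otimes L_j^{-1}$ is the inclusion of the $j$-th summand, up to a constant.

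\begin{prop}\label{series}
Assume that $(L_1,\dots,L_{n-1})$ is nonresonant up to order $m$. Then there are unique $\theta_\alpha\in\Gamma_1(L^\alpha)^{N+1}$, for $\alpha\in\N^I$ and $2\leq|\alpha|\leq m$, such that
$$F\Big(\sum_{\alpha\in\N^I,\ |\alpha|\leq m}\theta_\alpha y^\alpha\Big)=O(|y|^{m+1}).$$
\end{prop}

\begin{proof}
The terms of order $0$ and $1$ vanish by the choice of $\theta_0$ and $\theta_{e_j}$. Write $F^{(k)}$ for the $k$-linear map $d^kF(\theta_0)/k!$. For $|\alpha|\geq2$, the coefficient of $y^\alpha$ vanishes if and only if
\begin{equation}\label{recursion}
A_{L^\alpha}\theta_\alpha=-\sum_{k=2}^d\ \sum_{\beta_1+\dots+\beta_k=\alpha}F^{(k)}(\theta_{\beta_1},\dots,\theta_{\beta_k}),
\end{equation}
where the $\beta_i\in\N^I$ are nonzero. Suppose that these equations have been solved for all orders less than $|\alpha|$. The right hand side of \eqref{recursion} is then a known element of $\Gamma_d(L^\alpha)^s$.

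For each $z$, the affine cone over $X$ is smooth at $\theta_0(z)$. So the truncated solution, evaluated at $z$, can be continued to the next order. Hence the value at $z$ of the right hand side lies in the image of $dF(\theta_0(z))$. By Lemmas \ref{arith} and \ref{operator}, equation \eqref{recursion} has a unique solution.
\end{proof}

We write $\Theta_I=\sum_{\alpha\in\N^I}\theta_\alpha y^\alpha$ for this series, to whatever order it is defined.

\begin{remark}\label{param}
We shall use two consequences of \eqref{recursion}.
\begin{itemize}
\item[1)] Rescaling $\theta_{e_j}$ only rescales $y_j$. If $E$, $F$ and the $L_j$ vary holomorphically and remain nonresonant up to order $m$, we can locally choose the $\theta_{e_j}$ holomorphically. Then the $\theta_\alpha$ with $|\alpha|\leq m$ vary holomorphically too.
\item[2)] Let $X=X_F$ be a hypersurface, and let $G$ be a form of degree $d$ such that $G$ and $dG$ vanish along $E$. Replacing $F$ by $F+tG$ does not change the $L_j$, the $\theta_{e_j}$ or the operators $A_M$. So the coefficients $\theta_\alpha$ for $F+tG$ are polynomials in $t$.
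\end{itemize}
\end{remark}

\section{The Diophantine condition implies convergence}\label{conv}

We now assume that $E$ is Diophantine in $X$, so that $\Theta_I$ is defined to all orders.

\subsection{Small divisors}
For $\alpha\in\N^I$ with $|\alpha|\geq2$ put $\varepsilon_\alpha=\rho(L^\alpha,\Sigma)$. Define recursively
$$\delta_{e_j}=1,\qquad\delta_\alpha=\varepsilon_\alpha^{-1}\max\delta_{\beta_1}\cdots\delta_{\beta_k},$$
the maximum being over all decompositions of $\alpha$ into $k\geq2$ nonzero elements of $\N^I$. The following lemma is the counting argument of Siegel and Brjuno, in the form given in \cite{Po}. We include the proof.

\begin{lemma}\label{siegel}
There is a constant $C$ such that $\delta_\alpha\leq C^{|\alpha|}$.
\end{lemma}

\begin{proof}
Unwinding the recursion gives a rooted tree with $|\alpha|$ leaves, in which every inner vertex has at least two children. Each leaf is labelled by some $e_j$, and each inner vertex $v$ by the sum $\alpha_v$ of the labels of the leaves below it. We have $\delta_\alpha=\prod_v\varepsilon_{\alpha_v}^{-1}$, the product being over the inner vertices, and there are fewer than $|\alpha|$ of these.

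Fix $m\geq1$ and $S\in\Sigma$. Call an inner vertex $v$ \emph{bad} if $\rho(L^{\alpha_v},S)<\omega(m)/2$, with $\omega$ as in Lemma \ref{arith}. By that lemma a bad vertex has $|\alpha_v|>m$. If $v'$ is strictly below $v$ and both are bad, then $\alpha_v-\alpha_{v'}$ is a nonzero element of $\N^I$ with $\rho(L^{\alpha_v-\alpha_{v'}},\ocal)<\omega(m)$. Hence $|\alpha_v|-|\alpha_{v'}|>m$.

The bad vertices, with the induced order, form a forest. To each of them assign the leaves of the original tree which are below it, but below no lower bad vertex. These sets of leaves are disjoint. A vertex with at most one child in the forest receives more than $m$ leaves, so there are at most $|\alpha|/m$ such vertices. In any forest the vertices with two or more children are no more numerous than those with none. So there are at most $2|\alpha|/m$ bad vertices.

As $\Sigma$ has $n$ elements, at most $2n|\alpha|/m$ inner vertices have $\varepsilon_{\alpha_v}<\omega(m)/2$. Taking for $m$ the powers of $2$, we get
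$$
\frac{\log\delta_\alpha}{|\alpha|}\leq\log\frac2{\omega(1)}+2n\sum_{l\geq0}2^{-l}\log\frac2{\omega(2^{l+1})}<\infty.\qedhere
$$
\end{proof}

\begin{theorem}\label{convergence}
There is a constant $C$ such that $\|\theta_\alpha\|\leq C^{|\alpha|}$ for all $\alpha\in\N^I$. In the situation of Remark \ref{param}, 2), the constant can be chosen uniformly for $|t|\leq1$.
\end{theorem}

\begin{proof}
By homogeneity, $|F^{(k)}(\xi_1,\dots,\xi_k)|\leq B\,|\theta_0|^{d-k}|\xi_1|\cdots|\xi_k|$, where $B$ depends only on a bound for the coefficients of $F$. So \eqref{recursion} and Lemma \ref{operator} give
$$
\|\theta_\alpha\|\leq C_1\varepsilon_\alpha^{-\kappa}\sum_{k=2}^d\ \sum_{\beta_1+\dots+\beta_k=\alpha}\|\theta_{\beta_1}\|\cdots\|\theta_{\beta_k}\| .
$$
Let $a=\max_j\|\theta_{e_j}\|$, and let $u=\sum u_\alpha y^\alpha$ be the solution with $u(0)=0$ of
$$u=a\sum_{j\in I}y_j+C_1(u^2+\dots+u^d).$$
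It converges near $0$ by the implicit function theorem. Induction on $|\alpha|$ gives $\|\theta_\alpha\|\leq u_\alpha\delta_\alpha^\kappa$ for $\alpha\ne0$, and Lemma \ref{siegel} concludes the proof.
\end{proof}

\subsection{The Brody curves}
Let $\chi=(\chi_{L_j})_{j\in I}$. The total space $V_I$ of $\bigoplus_{j\in I}L_j$ is the quotient of $\C\times\C^I$ by the action
$$\lambda\cdot(z,y)=(z+\lambda,\chi(\lambda)y),\qquad\lambda\in\Lambda .$$
Let $V_I(r)$ be the tube $\{\max_j|y_j|<r\}$. For small $r$, Theorem \ref{convergence} shows that $\Theta_I$ converges on $\C\times\{\max|y_j|<r\}$ and has no zeros there. It satisfies
\begin{equation}\label{automorphy}
\Theta_I(z+\lambda,\chi(\lambda)y)=j_\lambda(z)\,\Theta_I(z,y),
\end{equation}
so it defines a holomorphic map $\iota_I:V_I(r)\to X$. On the zero section $\iota_I$ is the inclusion of $E$. Along the zero section its differential is injective, by the choice of the $\theta_{e_j}$. After shrinking $r$, the map $\iota_I$ is thus an embedding.

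Let $Z_I\subset X$ be the Zariski closure of its image. This is an irreducible variety of dimension $n-1$ or $n$. A form $P$ vanishes on $Z_I$ if and only if $P(\Theta_I)=0$.

\begin{prop}\label{leaves}
Let $0<|y_j|<r$ for all $j\in I$, and put $f_y(z)=[\Theta_I(z,y)]$. Then $f_y:\C\to X$ is a Brody curve whose derivative is also bounded from below by a positive constant. The closure of $f_y(\C)$ is a real analytic torus of dimension $n$, and its Zariski closure is $Z_I$.
\end{prop}

\begin{proof}
By Lemma \ref{arith}, no nontrivial character of $U(1)^I$ is trivial on $\chi(\Lambda)$. So $\chi(\Lambda)$ is dense in $U(1)^I$. It follows that the image of $\C\times\{y\}$ in $V_I$ is dense in
$$K_y=(\C\times U(1)^Iy)/\Lambda,$$
which is a torus of dimension $n$. The vector field $\partial/\partial z$ descends to $V_I$ and has no zeros, and $K_y$ is compact. This gives the two bounds for the derivative.

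If a form $P$ vanishes on $f_y(\C)$, it vanishes on $\iota_I(K_y)$. For each $z$ the holomorphic function $P(\Theta_I(z,\cdot))$ then vanishes on the distinguished boundary $U(1)^Iy$ of a polydisc. Hence it vanishes identically.
\end{proof}

\section{Plane cubics on Calabi--Yau hypersurfaces}\label{cubics}

From now until the end of Section \ref{proof} we take $N=n+1$ and $d=n+2$, and $E$ is a smooth plane cubic in $\PP^{n+1}$.

\begin{lemma}\label{irred}
If $F$ vanishes on $E$ and $dF$ has no zero on $E$, then $F$ is irreducible.
\end{lemma}

\begin{proof}
Suppose that $F=F'F''$ with nonconstant factors. One of them vanishes on $E$, and the other has a zero on $E$. At that point $dF=0$.
\end{proof}

\subsection{A special hypersurface}
Choose coordinates $(x,w)\in\C^3\times\C^{n-1}$ in which $E=\{c(x)=0,\ w=0\}$, and write $\theta_0=(x_0,0)$. The differentials $dc,dw_1,\dots,dw_{n-1}$ identify the normal bundle of $E$ in $\PP^{n+1}$ with
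$$\ecal=\ocal_E(3)\oplus\ecal',\qquad\ecal'=\ocal_E(1)^{\oplus(n-1)}.$$
Note that $\det\ecal=\ocal_E(d)$. If $X_F$ contains $E$ and is smooth along it, then $N_{E/X_F}$ is the kernel of $dF:\ecal\to\ocal_E(d)$. In particular it has trivial determinant.

\begin{prop}\label{example}
Let $L_1,\dots,L_{n-1}\in\Pic(E)$ have trivial product. There exist $F_0\in\pcal_d$ and $v_j\in\Gamma_1(L_j)^{n-1}$, $1\leq j\leq n-2$, with the following properties.
\begin{itemize}
\item[1)] $X_{F_0}$ contains $E$, is smooth along $E$, and $N_{E/X_{F_0}}\cong L_1\oplus\dots\oplus L_{n-1}$.
\item[2)] The vectors $v_1(z),\dots,v_{n-2}(z)$ are linearly independent for all $z$, and $F_0$ vanishes identically on
$$\Theta^0(z,y)=\Big(x_0(z),\sum_{j=1}^{n-2}y_jv_j(z)\Big).$$
\item[3)] There are $z_*\in\C$ and $y_*\in\C\smallsetminus\{0\}$ such that $dF_0$ vanishes at the point $p=(x_0(z_*),\,y_*v_1(z_*))$.
\end{itemize}
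\end{prop}

\begin{proof}
A line bundle of degree at least two on $E$ is globally generated. So $\ecal'\otimes L_j^{-1}$ and $\ecal\otimes L_j^{-1}$ are globally generated, and their sections generate any quotient. A general section of a globally generated bundle of rank at least two on a curve has no zeros.

We can therefore choose successively maps $v_j:L_j\to\ecal'$, for $j\leq n-2$, whose sum is injective on every fibre: at the $j$-th step the quotient of $\ecal'$ has rank $n-j\geq2$. In the same way we choose $L_{n-1}\to\ecal$ so that $L_1\oplus\dots\oplus L_{n-1}$ becomes a subbundle of $\ecal$. The quotient is the line bundle $\det\ecal=\ocal_E(d)$.

Plane curves are projectively normal. So the quotient map $\ecal\to\ocal_E(d)$ is given by forms $a_0(x)$ of degree $d-3$ and $a_1(x),\dots,a_{n-1}(x)$ of degree $d-1$. Put
$$F_0=a_0(x)\,c(x)+\sum_{i=1}^{n-1}a_i(x)\,w_i .$$
Then 1) holds. Writing $v_j=(v_{j,i})_i$, we have
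\begin{equation}\label{syzygy}
\sum_{i=1}^{n-1}a_i(x_0(z))\,v_{j,i}(z)=0\qquad(j\leq n-2),
\end{equation}
and 2) follows.

The component $L_{n-1}\to\ocal_E(3)$ is a section of a line bundle of degree $9$, so it vanishes at some point $z_*$. At that point the fibre of $L_1\oplus\dots\oplus L_{n-1}$ is contained in the fibre of $\ecal'$, hence equal to it. With $x_*=x_0(z_*)$, this means that
$$a_1(x_*)=\dots=a_{n-1}(x_*)=0,\qquad a_0(x_*)\neq0 .$$
Consider the covector $\gamma=\sum_iv_{1,i}(z_*)\,da_i(x_*)$ on $\C^3$. It annihilates $x_*$ by Euler's formula, and it annihilates $x_0'(z_*)$ by differentiation of \eqref{syzygy}. So $\gamma=\tau\,dc(x_*)$ for some $\tau\in\C$.

We may replace $a_i$ by $a_i+c\,b_i$, for $i\geq1$ and any forms $b_i(x)$ of degree $d-4\geq1$. This affects neither 1) nor 2), and it adds $\sum_iv_{1,i}(z_*)b_i(x_*)$ to $\tau$. So we may assume that $\tau\neq0$. At the point $(x_*,\,y\,v_1(z_*))$ we have
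$$dF_0=\big(a_0(x_*)+\tau y\big)\,dc .$$
Taking $y_*=-a_0(x_*)/\tau$ gives 3).
\end{proof}

\subsection{The space of pairs}
The smooth plane cubics in $\PP^{n+1}$ form a smooth irreducible variety of dimension $3(n-1)+9=3d$. Containing a given cubic imposes $h^0(\ocal_E(d))=3d$ independent conditions on $F\in\pcal_d$. So the pairs $(E,F)$ with $F|_E=0$ form a smooth irreducible variety $\wcal$, with
$$\dim\wcal=\dim\pcal_d .$$
Let $\wcal_m\subset\wcal$ be the set of pairs such that $X_F$ is smooth along $E$, and $N_{E/X_F}$ is a sum of line bundles of degree zero which are nonresonant up to order $m$.

\begin{prop}\label{pairs}
\begin{itemize}
\item[1)] $\wcal_m$ is open and connected, and its complement is thin. The summands $L_j$ are locally holomorphic functions on $\wcal_m$.
\item[2)] The pairs for which $E$ is not a Diophantine curve in $X_F$ form a thin subset of $\wcal$.
\item[3)] The projection $\wcal\to\pcal_d$ is dominant.
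\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{liouville} and Proposition \ref{example} there is a Diophantine pair, and it lies in every $\wcal_m$.

1) We obtain $\wcal_m$ by removing, a finite number of times, a closed analytic subset from a connected manifold. None of these subsets contains the Diophantine pair, so each is nowhere dense and has connected complement.

First remove the pairs for which $dF$ has a zero on $E$. For the others, write $\mathcal N=N_{E/X_F}$ and consider, for $M\in\Pic(E)$, the map
$$H^0(\ecal\otimes M^{-1})\to H^0(\ocal_E(d)\otimes M^{-1}).$$
Both spaces have dimension $3d$, and the kernel is $\operatorname{Hom}(M,\mathcal N)$. The determinant depends holomorphically on $(E,F,M)$. Remove the pairs for which it vanishes for all $M$.

For the remaining pairs, Riemann--Roch shows that $\mathcal N$ has no subbundle of positive degree. So $\mathcal N$ is semistable of degree zero. In the abelian category of such bundles the line bundles are simple objects. Hence nonzero maps $M_i\to\mathcal N$ from distinct $M_i\in\Pic(E)$ make $\bigoplus M_i$ a subbundle of $\mathcal N$. So the determinant has at most $n-1$ distinct zeros, with equality exactly when $\mathcal N$ is a sum of $n-1$ distinct line bundles of degree zero.

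The zeros thus form an analytic covering with $n-1$ sheets. Remove its branch locus; on the rest the $L_j$ are locally holomorphic. Finally remove the locus where one of the finitely many resonances of order at most $m$ holds. This locus is invariant under permutations of the $L_j$, so it is a well defined analytic subset.

2) Locally on $\wcal_1$ choose an ordering of the $L_j$. For fixed $E$, the map $F\mapsto(L_j)\in\T$ is holomorphic. The pairs at which this map is not a submersion form an analytic subset of $\wcal_1$, independent of the ordering. By Proposition \ref{example} every tuple in a nonempty open subset of $\T$ is attained. So by Sard's theorem this analytic subset is proper, hence thin.

Near any other pair, identify the groups $\Pic(E)$ with a fixed real torus. Then $(E,F)\mapsto(L_j)$ is a smooth submersion, and the assertion follows from Lemma \ref{liouville}.

3) At a point of $\wcal_1$ we have $H^0(N_{E/X_F})=0$. So $E$ is rigid in $X_F$, and the point is isolated in its fibre. Since $\dim\wcal=\dim\pcal_d$, the projection is dominant.
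\end{proof}

\section{The tube does not stay algebraic}\label{transc}

\subsection{Extension of algebraic functions}
An algebraic function which is holomorphic near the zero section of a line bundle usually acquires singularities further out. For a flat bundle of infinite order this cannot happen.

\begin{lemma}\label{extension}
Let $L\in\Pic(E)$ have infinite order, let $k\geq1$, and let
$$\nu(z,y)=\sum_{m\geq0}\nu_m(z)y^m,\qquad\nu_m\in\Gamma_k(L^m),$$
with $\limsup\|\nu_m\|^{1/m}<\infty$. Let $s\in\Gamma_k(\ocal)$ be nonzero. Assume that the function $\nu/s$, which is meromorphic near the zero section of $L$, is algebraic over the field of rational functions on the total space of $L$. Then the series converges on all of $\C^2$.
\end{lemma}

\begin{proof}
Suppose that $\limsup\|\nu_m\|^{1/m}=1/R>0$, and choose a subsequence along which this is a limit. The functions $\nu_m/\|\nu_m\|$ are bounded by $|\theta_0|^k$, and each of them attains this bound in a fixed period parallelogram. By Montel's theorem a further subsequence converges to a nonzero entire function. If $z$ is not a zero of that function, the radius of convergence of $\nu(z,\cdot)$ is exactly $R$.

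Consider the monic minimal polynomial of $\nu/s$. Let $B$ be the union of the poles of its coefficients and the zeros of its discriminant. This is an algebraic curve in the total space of $L$, possibly empty. Let $\widetilde B\subset\C^2$ be its inverse image. We can choose a small disc $U\subset\C$ such that:
\begin{itemize}
\item $s$ has no zero in $U$, and $\nu(z,\cdot)$ has radius of convergence $R$ for all $z\in U$;
\item over $U$, the set $\widetilde B$ is the union of the graphs of finitely many holomorphic functions $b_i$.
\end{itemize}
For $z\in U$ the function $\nu(z,\cdot)$ has a singular point on the circle $|y|=R$, and this point must belong to $\widetilde B$. So the closed sets $\{|b_i|=R\}$ cover $U$, and one of them has an interior point. The corresponding function $b_i$ is a constant $b\neq0$.

The analytic set $\widetilde B$ then contains the line $\C\times\{b\}$. Being $\Lambda$-invariant, it contains all the lines $\C\times\{\chi_L(\lambda)b\}$. There are infinitely many of these, because $L$ has infinite order. This contradicts the description of $\widetilde B$ over $U$.
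\end{proof}

\subsection{The first variation}
Fix a Diophantine tuple with trivial product, and let $F_0$, $\Theta^0$ and $p$ be as in Proposition \ref{example}. Put $I=\{1,\dots,n-2\}$. Choose linear forms $\ell(x)$ and $\mu(w)$ which do not vanish at $p$, and set
$$G=\ell^{\,n}\mu^2,\qquad F_t=F_0+tG\quad(t\in\C).$$
Then $G(p)\neq0$, while $G$ and $dG$ vanish along $E$. So $X_{F_t}$ is smooth along $E$, with the same normal bundle for all $t$, and it is irreducible by Lemma \ref{irred}.

Let $\Theta^t$ be the series $\Theta_I$ for $F_t$, with $\theta_{e_j}=(0,v_j)$. By uniqueness in Proposition \ref{series}, for $t=0$ it is the linear map $\Theta^0$ of Proposition \ref{example}. That map embeds the whole of $V_I$ as a smooth closed subvariety $Y$ of codimension two in $\PP^{n+1}\smallsetminus\{x=0\}$. By Remark \ref{param} and Theorem \ref{convergence}, the coefficients of $\Theta^t$ are polynomials in $t$, and $\Theta^t(z,y)$ is holomorphic in $(t,z,y)$ for $|t|<1$ and $y$ small.

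\begin{prop}\label{nonalg}
For every $D\geq d$ there is $t\in\C$ such that every form $P$ of degree $D$ with $P(\Theta^t)=0$ is a multiple of $F_t$.
\end{prop}

\begin{proof}
Suppose that this fails for some $D$. We proceed in three steps.

\smallskip
\emph{Step 1: the family of tubes is algebraic.} The condition $P(\Theta^t)=0$ is a system of linear equations in $P\in\pcal_D$, with coefficients in $\C[t]$. By assumption, for every value of $t$ its space of solutions has dimension greater than $\dim\pcal_{D-d}$. The same is then true over the field $\C(t)$. So there is a form $P_t$ with coefficients in $\C[t]$ which vanishes on $\Theta^t$ and is not divisible by $F_t$.

The polynomial $F_0+tG$ is irreducible in $\C[t,x,w]$, since $F_0$ and $G$ have no common factor. Hence the image of
$$(t,z,y)\mapsto\big(t,[\Theta^t(z,y)]\big)\in\C\times\PP^{n+1}$$
lies in the algebraic set $\{F_t=P_t=0\}$, which has dimension at most $n$.

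\smallskip
\emph{Step 2: the normal components of the first variation extend.} Put $\dot\Theta=\partial_t\Theta^t|_{t=0}$. Let $R$ be a form of degree $k\geq1$ vanishing on $Y$. Since $R(\Theta^0)=0$, the function $R(\Theta^t)/t$ is holomorphic at $t=0$, and its value there is
$$\nu_R=dR(\Theta^0)\,\dot\Theta .$$
Among the quotients of the coordinates by $\ell$, choose $u_1,\dots,u_{n-1}$ whose restrictions to $Y$ are algebraically independent. By Step 1, the $n+1$ functions
$$t,\qquad u_1(\Theta^t),\dots,u_{n-1}(\Theta^t),\qquad\frac{R(\Theta^t)}{t\,\ell(\Theta^t)^k}$$
satisfy a nonzero polynomial relation. We may assume that the polynomial is not divisible by $t$. Setting $t=0$ we get a nonzero relation between the $u_i(\Theta^0)$ and $\nu_R/\ell(x_0)^k$. As the $u_i(\Theta^0)$ are algebraically independent, $\nu_R/\ell(x_0)^k$ is algebraic over the field of rational functions on $V_I$.

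Trivialize the $L_j$ over a Zariski open subset of $E$. The relation can be written as a polynomial in the fibre coordinates and in $\nu_R/\ell(x_0)^k$, with coefficients in $\C(E)$. For $j=n-2,\dots,2$ in turn, divide it by the highest possible power of the $j$-th fibre coordinate and set that coordinate equal to zero. This shows that the restriction of $\nu_R/\ell(x_0)^k$ to the subbundle $L_1$ is algebraic.

From now on we restrict all functions to $y_2=\dots=y_{n-2}=0$, and write $y$ for $y_1$. The coefficient of $y^m$ in $\nu_R$ belongs to $\Gamma_k(L_1^m)$. By Theorem \ref{convergence} and Cauchy's estimate in $t$, its norm grows at most exponentially with $m$. By Lemma \ref{extension}, $\nu_R$ extends to an entire function of $(z,y)\in\C^2$.

\smallskip
\emph{Step 3: evaluation at the singular point.} The cone over $Y$ is smooth of codimension two at $p=\Theta^0(z_*,y_*)$. So there are forms $R_1,R_2$ vanishing on $Y$ whose differentials are independent at $p$. Since $F_0$ also vanishes on $Y$, we have
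$$dF_0(\Theta^0)=g_1\,dR_1(\Theta^0)+g_2\,dR_2(\Theta^0),$$
where $g_1,g_2$ are meromorphic functions on $\C^2$, given by Cramer's rule. They are holomorphic at $(z_*,y_*)$, and they vanish there because $dF_0(p)=0$.

Differentiating $F_t(\Theta^t)=0$ at $t=0$ gives
$$g_1\,\nu_{R_1}+g_2\,\nu_{R_2}+G(\Theta^0)=0$$
for small $y$. By Step 2 this is an identity between meromorphic functions on $\C^2$. Evaluating it at $(z_*,y_*)$ we obtain $G(p)=0$, a contradiction.
\end{proof}

\section{Almost every Calabi--Yau hypersurface contains a Zariski dense Brody curve}\label{proof}

\begin{theorem}\label{main}
Let $n\geq3$. There is a set of real Hausdorff codimension at least two in the space of forms of degree $n+2$ on $\C^{n+2}$ such that, for every $F$ outside this set, the hypersurface $X_F\subset\PP^{n+1}$ is smooth and contains a Zariski dense Brody curve.

More precisely, $X_F$ contains a Diophantine plane cubic, and there is a set $I$ such that all the curves $f_y$ of Proposition \ref{leaves} are Zariski dense in $X_F$. Each of them has derivative bounded above and below by positive constants, and its closure is a real analytic torus of dimension $n$.
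\end{theorem}

\begin{proof}
For $D\geq d$ and $m\geq1$, let $\bcal_{D,m}\subset\wcal_m$ be the set of pairs $(E,F)$ with the following property: for \emph{every} $I$ there is a form $P$ of degree $D$, not divisible by $F$, such that $P(\Theta_I)=O(|y|^{m+1})$.

We claim that $\bcal_{D,m}$ is a closed analytic subset of $\wcal_m$. Locally we can order the $L_j$. By Remark \ref{param}, the coefficients of $P(\Theta_I)$ up to order $m$ then define a holomorphic family of linear maps
$$\pcal_D\to\bigoplus_{\alpha\in\N^I,\ |\alpha|\leq m}\Gamma_D(L^\alpha).$$
The kernel always contains $F\cdot\pcal_{D-d}$, which has constant dimension. The locus where the kernel is larger is defined by the vanishing of minors. Its intersection over all $I$ does not depend on the ordering, and this proves the claim.

Given $D$, take $t$ as in Proposition \ref{nonalg}. Since $\pcal_D$ is finite dimensional, there is an integer $m(D)$ such that every $P\in\pcal_D$ with $P(\Theta^t)=O(|y|^{m(D)+1})$ satisfies $P(\Theta^t)=0$, and so is a multiple of $F_t$. Thus the pair $(E,F_t)$ lies in $\wcal_{m(D)}$ but not in $\bcal_{D,m(D)}$. As $\wcal_{m(D)}$ is connected, $\bcal_{D,m(D)}$ is nowhere dense in it, hence thin.

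Let $\bcal\subset\wcal$ be the union of the sets $\bcal_{D,m(D)}$ and of the set of pairs which are not Diophantine. It is thin by Proposition \ref{pairs}. Let $(E,F)\notin\bcal$. For every $D$ there is a set $I$ such that the only forms of degree $D$ vanishing on $Z_I$ are the multiples of $F$. One set $I$ serves for infinitely many $D$. A proper subvariety of $X_F$ is contained in a hypersurface not containing $X_F$ of every large degree. Hence $Z_I=X_F$ for this $I$, and Proposition \ref{leaves} gives the curves.

Finally, by Proposition \ref{pairs} the image of $\wcal$ contains a dense Zariski open subset of $\pcal_d$. The image of $\bcal$ is thin, because $\dim\wcal=\dim\pcal_d$. The forms defining singular hypersurfaces are a thin set too. Every $F$ outside the union of these exceptional sets has the required properties.
\end{proof}

\section{Brody curves and subvarieties}\label{subv}

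The curves of Theorem \ref{main} are not only Zariski dense. Their area is spread out in such a way that no subvariety captures a positive proportion of it.

\begin{cor}
Let $X=X_F$ and $f=f_y$ be as in Theorem \ref{main}. For every smooth $(1,1)$-form $\varphi$ on $X$ the limit
$$T(\varphi)=\lim_{R\to\infty}\frac1{\pi R^2}\int_{|z|<R}f^*\varphi$$
exists. It defines a nonzero closed positive current, supported on a real torus of dimension $n$, which gives no mass to any proper subvariety of $X$.
\end{cor}

\begin{proof}
The torus $K_y$ is a compact abelian group, isomorphic to $(\C\times U(1)^I)/\Lambda$, and $f$ is the composition of $\iota_I$ with a homomorphism $\C\to K_y$ having dense image. The density of $f^*\varphi$ with respect to Lebesgue measure is the pullback of a continuous function on $K_y$. By Weyl's equidistribution theorem, the limit exists and is the Haar integral of this function.

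So $T$ is positive, and its trace measure has a continuous positive density with respect to Haar measure. It is closed by Stokes' formula, since $f(\{|z|=R\})$ has length $O(R)$. A proper subvariety of $X$ does not contain the torus, so it meets it in a proper real analytic subset, which has measure zero.
\end{proof}

Sections \ref{formal} and \ref{conv} do not use the hypersurface structure. For an arbitrary variety they give the following alternative.

\begin{theorem}\label{alternative}
Let $X$ be an irreducible projective variety of dimension $n\geq3$, and let $E$ be a Diophantine elliptic curve in its smooth locus. Then either $X$ contains a Zariski dense Brody curve, or $E$ lies on a prime divisor of $X$ whose desingularizations have Kodaira dimension $-\infty$. When $n=3$, this divisor is a birationally ruled surface.
\end{theorem}

\begin{proof}
Fix $I$. If $Z_I=X$ we conclude by Proposition \ref{leaves}. Otherwise $Z_I$ is a prime divisor containing $E$. Let $\widetilde Z$ be a desingularization of it. The map $\iota_I$ induces a meromorphic map $V_I(r)\dashrightarrow\widetilde Z$ of maximal rank between manifolds of the same dimension. So a nonzero $m$-canonical form on $\widetilde Z$, with $m\geq1$, pulls back to a nonzero holomorphic form
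$$\Big(\sum_{\alpha\in\N^I}h_\alpha(z)y^\alpha\Big)\Big(dz\wedge\bigwedge_{j\in I}dy_j\Big)^{m}$$
on $V_I(r)$. Invariance under $\Lambda$ makes $h_\alpha$ a holomorphic section of $L^{-\beta}$, where $\beta=\alpha+m\sum_{j\in I}e_j$. This line bundle is nontrivial of degree zero by Lemma \ref{arith}, so $h_\alpha=0$. Hence all the plurigenera of $\widetilde Z$ vanish. For $n=3$, the Enriques classification shows that $\widetilde Z$ is birationally ruled.
\end{proof}

\begin{remark}
Three limits of Theorem \ref{main} should be kept in mind.
\begin{itemize}
\item[1)] The curves are Zariski dense, but not dense in the euclidean topology.
\item[2)] The exceptional set is thin, but we do not show that it lies in a countable union of proper subvarieties. It contains the hypersurfaces all of whose plane cubics fail the Diophantine condition. Without an arithmetic condition, linearization can fail already for elliptic curves in rational surfaces \cite{FT}.
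\item[3)] The construction starts from an elliptic curve. We do not know whether every projective Calabi--Yau manifold contains a Zariski dense Brody curve.
\end{itemize}
\end{remark}

\end{document}
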